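\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\GG}{\mathcal G}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Id}{\mathrm{Id}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}
\title[Reachable states of the nonlinear KdV equation]{Reachable states of the nonlinear Korteweg--de Vries equation by the flatness approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the nonlinear Korteweg--de Vries equation on an interval, controlled through its left Dirichlet value. Small compatible states that are holomorphic in a large disk are known to be reachable. We determine, with no smallness assumption, all the final states of trajectories with a control of Gevrey order $3$: they are the compatible functions that extend meromorphically, with trivial monodromy, to a neighborhood of a closed regular hexagon. The states reachable from a given initial state form an open and proper subset of this class.
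\end{abstract}

\maketitle

\section{Introduction}
Long waves in a shallow channel are modeled by the Korteweg--de Vries (KdV) equation
\begin{equation}\label{kdv}
y_t+y_{xxx}+ay_x+yy_x=0,
\end{equation}
where $y=y(x,t)$ is real and $a\ge0$ is a constant. We consider it for $x\in(-1,0)$ and $t\in(0,T)$, with the conditions
\begin{gather}
y(0,t)=y_x(0,t)=0,\label{bc}\\
y(-1,t)=u(t),\qquad y(x,0)=y_0(x).\label{ic}
\end{gather}
The function $u$ is the control. We use the global well-posedness theorem of Bona, Sun and Zhang \cite{BSZ}, applied to $y+a-1$, in the following form. For $y_0\in L^2(-1,0)$ and $u\in C^\infty([0,T])$, the system has a unique solution in
\[
X:=C([0,T];L^2(-1,0))\cap L^2(0,T;H^1(-1,0)).
\]
This solution depends continuously on $y_0$. It is smooth on $[-1,0]\times[0,T]$ if $y_0$ is smooth and compatible to all orders with the boundary data.

The system is locally controllable to trajectories \cite{R2004,GG}, but a smoothing effect rules out exact controllability in Sobolev spaces. For the \emph{linear} equation $y_t+y_{xxx}+ay_x=0$, Martin, Rivas, Rosier and Rouchon \cite[Theorem 1.2]{MRRR} proved that a state is reachable from $0$, with a control of Gevrey order $3$, if it satisfies the compatibility conditions at $x=0$ and is holomorphic in a disk $\{|x|<R\}$ with $R>e^{1/(3e)}(1+a)^{1/3}$. Laurent, Rivas and Rosier \cite[Section 2.1]{LRR} treated \eqref{kdv} with $a=1$. They joined any two \emph{small} compatible states that are holomorphic in a disk of radius $R>12e^{1/(3e)}$. Both results give sufficient conditions only. For the linear heat equation, the works \cite{MRR,DE,HKT,HO} led to an exact answer, namely the Bergman space of a square; see \cite{ET} for semilinear heat equations.

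We consider two questions for the nonlinear equation and for data of any size.\\
1. (Reachable states) Which functions occur as $y(\cdot,T)$ for some trajectory?\\
2. (Exact controllability) Which of them can be reached from a given $y_0$?\\
For the linear equation the two questions coincide, because of null controllability. We shall see that they differ for \eqref{kdv}.

Some notation is needed. We write $u\in G^3$ if $|u^{(n)}|\le C^{1+n}n!^3$, and $y\in G^{1,3}$ if $|\partial_x^i\partial_t^ny|\le C^{1+i+n}\,i!\,n!^3$, for some $C$ and all $i,n\ge0$. As in \cite{MRRR,LRR}, the controls are taken in $G^3$, and we set
\[
\RR_T(y_0):=\{y(\cdot,T);\ y\text{ solves \eqref{kdv}--\eqref{ic} for some }u\in G^3([0,T])\}.
\]
A smooth solution of \eqref{kdv} satisfies $\partial_t^ny=J_ny$, where
\[
J_0f=f,\qquad J_{n+1}f=-(J_nf)'''-a(J_nf)'-\sum_{j=0}^n\binom nj J_jf\,(J_{n-j}f)'.
\]
Let $\HH_R\subset\C$ be the open regular hexagon with vertices $Re^{il\pi/3}$, $0\le l\le5$. For a function $f$ that is meromorphic in $\HH_R$ and regular at $0$, we consider two conditions.
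\begin{itemize}
\item[(M1)] (Trivial monodromy) At each pole $x_0$ there is an integer $\nu\ge1$ such that
\[
f(x)=-\frac{6\nu(\nu+1)}{(x-x_0)^2}+\sum_{j\ge0}c_j(x-x_0)^j,\qquad c_1=c_3=\dots=c_{2\nu-1}=0.
\]
\item[(M2)] (Compatibility) $(J_nf)(0)=(J_nf)'(0)=0$ for all $n\ge0$.
\end{itemize}
For $R>1$, let $\MM_R$ be the set of meromorphic functions in $\HH_R$ that are real and finite on $[-1,0]$ and satisfy (M1) and (M2). We identify them with their restrictions to $[-1,0]$, and we put $\MM:=\bigcup_{R>1}\MM_R$.

Our first result answers the first question.

\begin{thm}\label{thm1}
We have
\[
\bigcup_{T>0}\ \bigcup_{y_0\in L^2(-1,0)}\RR_T(y_0)=\MM .
\]
More precisely, the following holds.
\begin{enumerate}
\item[(i)] Let $y_0\in L^2(-1,0)$ and $T>0$. If $u\in G^3([0,T])$, then $y(\cdot,T)\in\MM$. If $u$ is only in $C^\infty([0,T])$, then $y(\cdot,T)$ still has a meromorphic extension to $\HH_1$ satisfying {\rm(M1)} and {\rm(M2)}.
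\item[(ii)] For every $y_1\in\MM$ there are $T>0$ and a solution $y\in G^{1,3}([-1,0]\times[0,T])$ of \eqref{kdv}--\eqref{bc} with $y(\cdot,T)=y_1$.
\end{enumerate}
\end{thm}

The second result concerns exact controllability. Its first part says that every reachable set is open in $\MM$, whatever the size of the states involved.

\begin{thm}\label{thm2}
Let $T>0$ and $R>1$.
\begin{enumerate}
\item[(i)] Let $y_0\in L^2(-1,0)$ and $\bar y_1\in\RR_T(y_0)\cap\MM_R$. There are $\delta>0$ and a compact set $\Gamma\subset\HH_R$, containing no pole of $\bar y_1$, such that every $y_1\in\MM_R$ with $\sup_\Gamma|y_1-\bar y_1|\le\delta$ belongs to $\RR_T(y_0)$.
\item[(ii)] There is $\delta>0$ such that any $y_0,y_1\in\MM_R$ bounded by $\delta$ in $\HH_R$ are the initial and final states of a solution $y\in G^{1,3}([-1,0]\times[0,T])$ of \eqref{kdv}--\eqref{bc}.
\item[(iii)] For $c\ge0$, let $f_c$ be the steady state defined by $f_c''+af_c+\frac12f_c^2=c$, $f_c(0)=f_c'(0)=0$. Then $f_c\in\RR_{T_c}(0)$ for some $T_c>0$.
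\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}
\item Part (ii) replaces the disk of radius $12e^{1/(3e)}$ in \cite{LRR} by any neighborhood of $\overline{\HH_1}$, a hexagon inscribed in the unit circle. By Theorem \ref{thm1}, the target must extend meromorphically to such a neighborhood. The same hexagon replaces the disk of \cite{MRRR} for the linear equation; see Remark \ref{remlin}.
\item Poles do occur. For $c>0$ we have $f_c=-a-12\wp(\cdot-x_c)$, where the Weierstrass function $\wp$ has invariants $g_2\sim c/6$ and $g_3=O(c)$ as $c\to\infty$. Its period lattice has mesh of order $c^{-1/4}$. Hence every disk in $\C$ contains a pole of some state reachable from rest, and no space of holomorphic functions on a fixed domain contains all these states.
\end{enumerate}
\end{rem}

One may ask whether the system is globally exactly controllable in $\MM$. The answer is positive if poles are allowed on $[-1,0]$ at intermediate times, and negative otherwise. A \emph{meromorphic solution} on $\HH_R\times I$ is a function $y$ such that each $y(\cdot,t)$ is meromorphic in $\HH_R$, the set of $(x,t)$ for which $x$ is not a pole is relatively open, and $y$ is a smooth solution of \eqref{kdv} on that set. For $f\in L^2(-1,0)$, let
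\begin{equation}\label{defE}
\EE(f):=\int_{-1}^0(1+x)^6\psi^2\,dx,\quad\text{where}\quad \psi''+\Big(\frac f6+\frac a4\Big)\psi=0,\quad\psi(0)=0,\quad\psi'(0)=1.
\end{equation}

\begin{thm}\label{thm3}
\begin{enumerate}
\item[(i)] For all $y_0,y_1\in\MM$ and $T>0$, there are $R>1$ and a meromorphic solution on $\HH_R\times[0,T]$, real for real $x$, which satisfies \eqref{bc}, $y(\cdot,0)=y_0$ and $y(\cdot,T)=y_1$.
\item[(ii)] If $y_1\in\RR_T(y_0)$, then $\EE(y_1)\le\max(\EE(y_0),1/6)$. For every $y_0\in L^2(-1,0)$, the set $\bigcup_{T>0}\RR_T(y_0)$ is not dense in $L^2(-1,0)$, whereas $\MM$ is dense.
\end{enumerate}
\end{thm}

Thus $\RR_T(y_0)$ is an open and proper subset of $\MM$. We do not obtain a description of its boundary.

Following \cite{MRRR}, we parameterize the trajectories by the flat output $z=y_{xx}(0,\cdot)$, and we prove a flatness property, a smoothing effect and a Borel theorem. Power series cannot go past the first pole, so we replace them by the $\db$-dressing method of soliton theory \cite{ZM,JMM}. Inverse scattering has been used before to continue KdV solutions meromorphically: by Domrin \cite{Dom} for local solutions holomorphic in both $x$ and $t$, and by Rybkin \cite{Ryb} for the Cauchy problem on the line. In our problem the time regularity is the borderline class $G^3$ and the continuation stops at a finite distance. The main task is to obtain the same constant in the three steps.

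Section \ref{sec2} contains the flatness property (Proposition \ref{flat}), the smoothing effect (Proposition \ref{smooth}) and the proof of Theorem \ref{thm1}(i). Section \ref{sec3} contains the Borel theorem (Proposition \ref{borel}) and the remaining proofs. Two lemmas are proved in the appendix.

\section{Meromorphic extension by the flatness approach}\label{sec2}

\subsection{Preliminaries}
For a smooth function $z$ on a compact interval $I$, with values in a Banach space, let
\[
\|z\|_{R,I}:=\sum_{n\ge0}\frac{\rho^{3n}}{(3n)!}\sup_I\|z^{(n)}\|,\qquad\text{where }\rho=\frac{\sqrt3}2R\text{ is the inradius of }\HH_R .
\]
This norm is submultiplicative, since $\binom nj\le\binom{3n}{3j}$. For any interval $I$, we denote by $\GG_R(I)$ the space defined by these norms on the compact subintervals of $I$. Cutoff functions of time are always chosen Gevrey of order $2$, so that they belong to every $\GG_R$. The next lemma is proved in the appendix.

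\begin{lem}\label{inv}
Let $I$ be compact and let $A\in\GG_R(I)$ take its values in the invertible elements of a unital Banach algebra. Then $A^{-1}\in\GG_R(I)$.
\end{lem}

By induction, $J_nf-(-1)^nf^{(3n)}$ is a real polynomial in the derivatives of $f$ of order less than $3n$. This gives the following fact.
\begin{itemize}
\item[(J)] The Taylor coefficients of $f$ at $0$ are universal real polynomials in the numbers $(J_nf)^{(i)}(0)$, $n\ge0$, $0\le i\le2$.
\end{itemize}

We put $q=-y/6$. The Lax pair of \eqref{kdv}, with spectral parameter $k\in\C$, is
\begin{align}
\psi_{xx}&=(q+k^2)\psi,\label{lax1}\\
\psi_t&=(2q-4k^2-a)\psi_x-q_x\psi.\label{lax2}
\end{align}
If $\psi$ solves \eqref{lax1} and $\omega$ is the left side of \eqref{lax2} minus its right side, then
\begin{equation}\label{lax3}
\omega_{xx}-(q+k^2)\omega=-\tfrac16(y_t+y_{xxx}+ay_x+yy_x)\psi .
\end{equation}
By Fuchs' theorem and \cite[Proposition 3.3]{DG}, a meromorphic function $f$ in $\HH_R$ satisfies (M1) if and only if, for $q=-f/6$ and every $k$, all the solutions of \eqref{lax1} are meromorphic in $\HH_R$. It is enough to check this for $k\ne0$, as the monodromy is continuous in $k$.

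Finally, let
\[
\Omega=4k^3+ak,\qquad\theta=kx-\Omega t .
\]
Then $|2\Omega|^{1/3}=2|k|+O(1)$. If $|\re\Omega|\le1$, then $\cos(3\arg k)=O(|k|^{-2})$, so that
\begin{equation}\label{rays}
\arg k\in\frac\pi6+\frac\pi3\mathbb Z+O(|k|^{-2})\quad\text{as }k\to\infty,\qquad \sup_{x\in\HH_R}|\re(kx)|\le\frac{\sqrt3}2R|k|+C .
\end{equation}

\subsection{Construction of meromorphic solutions}
An \emph{$R$-pair} consists of two functions $m_+$ and $m_-$, holomorphic in $D_\pm=\{|k|>\kappa,\ \pm\re\Omega>-1\}$ for some $\kappa \geq 1$, such that
\begin{equation}\label{pair}
|m_\pm-k|\le C_0|k|^{-1}\ \text{ in }D_\pm,\qquad|m_+-m_-|\le C_0e^{-\sqrt3R|k|}\ \text{ in }D_+\cap D_- .
\end{equation}
We may assume that $\kappa^2\ge2C_0$. A sequence of $R$-pairs \emph{converges} if $\kappa$ and $C_0$ are fixed and the functions converge pointwise.

We attach a solution of \eqref{kdv} to each $R$-pair. Write $\check g(k)=g(-k)$, $\db=\partial/\partial\bar k$, and
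\[
\CC g(k)=\frac1\pi\int_\C\frac{g(\ell)}{k-\ell}\,dA(\ell).
\]
The operator $\CC$ is bounded from $L^1\cap L^3$ to the bounded H\"older continuous functions of exponent $1/3$, and $\db\CC g=g$. If $|g|\le e^{-\varepsilon|k|}$, then, uniformly in $g$ and for every $n\ge0$,
\begin{equation}\label{exp}
\CC g(k)=\sum_{j=1}^nk^{-j}\,\frac1\pi\int_\C\ell^{j-1}g\,dA+O(|k|^{-n-1})\qquad(k\to\infty).
\end{equation}

Fix a smooth $\eta:\R\to[0,1]$, equal to $0$ on $(-\infty,-\frac12]$ and to $1$ on $[\frac12,\infty)$. The function
\[
m=k+\eta(|k|-\kappa-1)\big[\eta(\re\Omega)(m_+-k)+(1-\eta(\re\Omega))(m_--k)\big]
\]
is smooth in $\C$, equals $k$ near $0$, and satisfies $|m-\check m|\ge|k|$. Put
\[
b=\frac{\db m}{m-\check m},\qquad h=e^{-\CC b},\qquad r=-b\,h/\check h .
\]
The functions $b$ and $r$ are smooth, supported in $\{|k|\le\kappa+2\}\cup\{|\re\Omega|\le1\}$, and bounded by $C(1+|k|)e^{-\sqrt3R|k|}$. Moreover $h\to1$ at infinity. Since $\db h=-bh$ and $\db(hm)=-bh\check m$, both $h$ and $hm$ solve
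\begin{equation}\label{dbar}
\db\phi=r\check\phi\quad\text{in }\C .
\end{equation}
Continuous solutions of \eqref{dbar} are smooth. They remain solutions when multiplied by even entire functions.

On the space $C_b(\C)$ of bounded continuous functions, define
\[
K(x,t)\chi=\CC(re^{-2\theta}\check\chi),\qquad x\in\HH_R,\ t\in\R .
\]
For $x\in\HH_{R'}$, $R'<R$, and $t$ bounded, \eqref{rays} gives
\begin{equation}\label{kernel}
|\partial_x^i\partial_t^n(re^{-2\theta})|\le C|2k|^i|2\Omega|^n(1+|k|)e^{-\sqrt3(R-R')|k|}.
\end{equation}
Hence $K$ is smooth in $(x,t)$ and holomorphic in $x$. It is compact by \eqref{exp} and Ascoli's theorem. Let $U\subset\HH_R\times\R$ be the open set where $\Id-K$ is invertible. On $U$ we define
\[
\chi=(\Id-K)^{-1}1\sim1+\sum_{j\ge1}\chi_j(x,t)k^{-j},\qquad\psi=e^\theta\chi,\qquad q=2\partial_x\chi_1,\qquad y=-6q .
\]
The expansion comes from \eqref{exp}, and it can be differentiated in $x$ and $t$. At this stage $y$ may be complex-valued for real $x$.

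\begin{lem}\label{dress}
\begin{enumerate}
\item[(a)] Equations \eqref{lax1}, \eqref{lax2} and \eqref{kdv} hold in $U$.
\item[(b)] Let $(x,t)\in\HH_R\times\R$. Suppose that \eqref{dbar} has solutions $\alpha,\beta$ with $e^{-\theta}\alpha\to1$ and $e^{-\theta}(\beta-k\alpha)\to0$ as $k\to\infty$. Then $(x,t)\in U$, and $(\psi,\psi_x)=(\alpha,\beta)$ at $(x,t)$.
\item[(c)] If $(0,t)\in U$, then $y(\cdot,t)$ is meromorphic in $\HH_R$ and satisfies {\rm(M1)}. Its poles are exactly the points $x$ with $(x,t)\notin U$.
\item[(d)] The function $y$ is in $G^{1,3}$ on each compact rectangle of $U\cap\R^2$. If $I$ is a compact interval and $\{0\}\times I\subset U$, then $y_{xx}(0,\cdot)\in\GG_{R'}(I)$ for all $R'<R$.
\item[(e)] Let a sequence of $R$-pairs converge to $(m_+,m_-)$. Then each compact subset of $U$ lies in the corresponding sets $U_j$ for large $j$, and the functions $y_{xx}(0,\cdot)$ in {\rm(d)} converge in $\GG_{R'}(I)$.
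\end{enumerate}
\end{lem}

\begin{proof}
By Liouville's theorem, $\phi=e^\theta\nu$ is a solution of \eqref{dbar} with $\nu\to c$ at infinity if and only if $\nu\in C_b(\C)$ and $(\Id-K)\nu=c$. So, at a point of $U$, a solution with $e^{-\theta}\phi\to0$ is zero. Also, $\psi$ and its derivatives in $x$ and $t$ solve \eqref{dbar}.

(a) We have $e^{-\theta}(\psi_{xx}-(q+k^2)\psi)=\chi_{xx}+2k\chi_x-q\chi=O(1/k)$. This proves \eqref{lax1}, and the coefficient of $1/k$ gives $\partial_x^2\chi_1+2\partial_x\chi_2=q\chi_1$. Next,
\begin{align*}
e^{-\theta}\omega&=\chi_t+(4k^2+a-2q)\chi_x-2kq\chi+q_x\chi\\
&=k(4\partial_x\chi_1-2q)+(4\partial_x\chi_2-2q\chi_1+q_x)+O(1/k)=O(1/k).
\end{align*}
Thus $\omega=0$, and \eqref{kdv} follows from \eqref{lax3}.

(b) A solution of \eqref{dbar} satisfies $\db\check\phi=-\check r\phi$. Therefore the bracket $[\phi_1,\phi_2]=\phi_1\check\phi_2-\check\phi_1\phi_2$ of two solutions is entire and odd. As $\theta$ is odd, $[\beta,\alpha]=2k+o(k)$, and so $[\beta,\alpha]=2k$. Let $\nu\in\ker(\Id-K)$ and $\phi=e^\theta\nu$. Since $\nu=O(1/k)$, the brackets $[\phi,\alpha]$ and $[\phi,\beta]$ are bounded, hence zero. For $k\ne0$ this is an invertible linear system for $(\phi,\check\phi)$, so $\nu=0$. By the Fredholm alternative, $(x,t)\in U$. Finally $e^{-\theta}(\psi-\alpha)\to0$ gives $\psi=\alpha$, and then $e^{-\theta}(\psi_x-\beta)=\chi_x-e^{-\theta}(\beta-k\alpha)\to0$ gives $\psi_x=\beta$.

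(c) By the analytic Fredholm theorem, $x\mapsto\chi(x,t,\cdot)\in C_b(\C)$ is meromorphic in $\HH_R$, and so is $q(\cdot,t)$. For $k\neq0$ the functions $\psi(\cdot,t,\pm k)$ are meromorphic solutions of \eqref{lax1}. They are independent because $[\psi_x,\psi]=2k$. This gives (M1).

Suppose that $x_0$ is not a pole of $q(\cdot,t)$. By \eqref{lax1}, $\chi(\cdot,t,k)$ is regular at $x_0$ for each $k$. The Laurent coefficients of negative order of the $C_b(\C)$-valued function $\chi$ therefore vanish. So the identities $\chi=1+K\chi$ and $\chi_x=K_x\chi+K\chi_x$ persist at $x_0$. They show that (b) applies with $(\alpha,\beta)=(\psi,\psi_x)$. Hence $(x_0,t)\in U$.

(d) For any $\rho>0$ we have $|2\Omega|^n\le C(3n)!\rho^{-3n}e^{2\rho|k|}$. By \eqref{kernel}, if $R'+R''<R$ and $I$ is compact, then $x\mapsto K(x,\cdot)$ is holomorphic from $\HH_{R''}$ to the Banach algebra of operator-valued functions in $\GG_{R'}(I)$. The same estimates hold for the linear form $\chi\mapsto\frac1\pi\int re^{-2\theta}\check\chi\,dA$, which maps $\chi$ to $\chi_1$. By Lemma \ref{inv}, $x\mapsto y(x,\cdot)\in\GG_{R'}(I)$ is holomorphic near each $x_0\in\HH_{R''}$ with $\{x_0\}\times I\subset U$. Cauchy's inequalities give the first claim. For the second one, take $x_0=0$ and $R''$ small.

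(e) The function $\db m$ involves the values of $m_\pm$ but not their derivatives. By dominated convergence, $e^{c|k|}(r_j-r)\to0$ in $L^1\cap L^3$ for each $c<\sqrt3R$. So the operators and linear forms used in (d) converge in $\GG_{R'}(I)$, uniformly for $x\in\HH_{R''}$. It remains to recall that the invertible elements of a Banach algebra form an open set on which inversion is continuous.
\end{proof}

\subsection{Flatness property}
We now solve the Cauchy problem in the space variable, for a flat output of any size.

\begin{prop}\label{flat}
Let $I$ be an open interval, $R>0$, and let $z\in\GG_R(I)$ be real. There is a unique meromorphic solution $y^z$ on $\HH_R\times I$, with no pole on $\{x=0\}$, such that
\[
y^z(0,t)=y^z_x(0,t)=0,\qquad y^z_{xx}(0,t)=z(t).
\]
It has the following properties.
\begin{enumerate}
\item[(a)] The function $y^z(\cdot,t)$ is real on the real axis, satisfies {\rm(M1)} and {\rm(M2)}, and depends only on the sequence $(z^{(n)}(t))_{n\ge0}$.
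\item[(b)] Let $Q\subset(-R,R)\times I$ be a compact rectangle containing no pole of $y^z$. Then $y^z\in G^{1,3}(Q)$. If $z_j\to z$ in $\GG_R(I)$, then $y^{z_j}$ has no pole in $Q$ for large $j$.
\end{enumerate}
\end{prop}

\begin{proof}
Uniqueness and all of (a) except (M1) follow from $\partial_t^ny=J_ny$ and (J). The statement is thus local in time. After a cutoff and a translation, we may assume that $w:=-z/6$ is supported in $[0,S]$, and work for $t\in[0,S]$. For the required solution, \eqref{lax1}--\eqref{lax2} at $x=0$ would read, with $(\alpha,\beta)=(\psi,\psi_x)$,
\begin{equation}\label{tsys}
\alpha_t=-(4k^2+a)\beta,\qquad\beta_t=-(k\Omega+w)\alpha .
\end{equation}
We build an $R$-pair from this system.

Let $\GG^0$ be the closed ideal of $\GG_R([0,S])$ formed by the functions vanishing to infinite order at $0$ and $S$. Put $t_-=0$, $t_+=S$ and
\[
T_\pm F(t)=\int_{t_\pm}^te^{2\Omega(t-s)}F(s)\,ds,\qquad T_0F(t)=\int_0^tF(s)\,ds .
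\]
On $\GG^0$ these operators commute with $\partial_t$. For $\pm\re\Omega>-1$, they therefore map $\GG^0$ to $\GG_R([0,S])$ with norm at most $Se^{2S}$. If $\kappa$ is large and $k\in D_\pm$, a Neumann series solves
\[
F_\pm=w\Big(1+\frac1{2k}(T_\pm-T_0)F_\pm\Big)
\]
in $\GG^0$. The solution is holomorphic in $k$, continuous in $w$, and of norm at most $2\|w\|_{R,[0,S]}$. Let $A_\pm=1-T_0F_\pm/(2k)$ and $B_\pm=T_\pm F_\pm/(2k)$. Dropping the signs, we have
\[
F=w(A+B),\qquad A_t=-\frac F{2k},\qquad B_t=2\Omega B+\frac F{2k}.
\]
Hence $(\alpha_\pm,\beta_\pm)=e^{-\Omega t}\big(A_\pm+B_\pm,\,k(A_\pm-B_\pm)\big)$ solves \eqref{tsys}. As $B_t=O(1/k)$, we also get
\begin{equation}\label{AB}
A_\pm=1+O(|k|^{-1}),\qquad B_\pm=O(|k|^{-4})\qquad\text{uniformly on }[0,S].
\end{equation}

Define $m_\pm=\beta_\pm(0)/\alpha_\pm(0)$. Then $m_-=k$ and $m_+=k-2kB_+(0)/(1+B_+(0))$. For $k\in D_+\cap D_-$, integrating by parts $n$ times gives
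\[
|2\Omega|^n\,|2kB_+(0)|\le Se^{2S}\sup|F_+^{(n)}| .
\]
Multiply by $\rho^{3n}/(3n)!$, with $\rho=\sqrt3R/2$, and sum over $n$. Since $\sum_n s^{3n}/(3n)!\sim e^s/3$ as $s\to+\infty$, we obtain $|2kB_+(0)|\le Ce^{-\sqrt3R|k|}$. So $(m_+,m_-)$ is an $R$-pair, and convergent functions $z_j$ produce convergent pairs.

We apply Lemma \ref{dress}. Let $(\alpha,\beta)$ be the solution of \eqref{tsys} equal to $(h,hm)$ at $t=0$. The fundamental matrix of \eqref{tsys} is entire and even in $k$, so $\alpha$ and $\beta$ solve \eqref{dbar} for each $t$. For large $k$, $(\alpha,\beta)/h$ is a convex combination of the vectors $(\alpha_\pm,\beta_\pm)/\alpha_\pm(0)$. By \eqref{AB}, $e^{\Omega t}\alpha\to1$ and $e^{\Omega t}(\beta-k\alpha)\to0$. Lemma \ref{dress}(b) shows that $\{0\}\times[0,S]\subset U$ and that $(\psi,\psi_x)=(\alpha,\beta)$ there.

This vector thus solves both \eqref{tsys} and the system deduced from \eqref{lax1}--\eqref{lax2}, namely
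\[
\alpha_t=-q_x\alpha+(2q-4k^2-a)\beta,\qquad\beta_t=\big((2q-4k^2-a)(q+k^2)-q_{xx}\big)\alpha+q_x\beta .
\]
Its values at $k$ and $-k$ are independent for $k\ne0$, so the two systems have the same coefficients. Hence $q=q_x=0$ and $q_{xx}=w$ at $x=0$. The remaining claims follow from Lemma \ref{dress}(a), (c), (d) and (e).
\end{proof}

\subsection{Smoothing effect}
The next result shows that the flat output of any trajectory has the regularity required in Proposition \ref{flat}, with the matching constant.

\begin{prop}\label{smooth}
Let $y\in C^\infty([-L,0]\times[t_0,t_1])$ be a real solution of \eqref{kdv}--\eqref{bc}. Then $z=y_{xx}(0,\cdot)$ belongs to $\GG_R((t_0,t_1))$ for every $R<L$.
\end{prop}

The proof uses Kato's identity \cite{Kato}: if $V_t+V_{xxx}=G$ and $\varphi$ is a smooth weight, then, with integrals over $(-1,0)$,
\begin{multline}\label{kato}
\frac d{dt}\int\varphi V^2+3\int\varphi_xV_x^2+\Big[\varphi(2VV_{xx}-V_x^2)-2\varphi_xVV_x+\varphi_{xx}V^2\Big]_{-1}^0\\
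=\int(\varphi_t+\varphi_{xxx})V^2+2\int\varphi VG .
\end{multline}

\begin{proof}
Replacing $y$ by $L^2y(Lx,L^3t)$ and $a$ by $aL^2$, we assume that $L=1$. Fix $t_0'\in(t_0,t_1)$ and $\rho_1<\sqrt3/2$. Let $\zeta(t)\in[0,1]$ be smooth, with $\zeta(t_0)=0$ and $\zeta=1$ on $[t_0',t_1]$. Put $\phi=(1+x)\zeta$ and $Y_n=\partial_t^ny$, and let $\|\cdot\|$ be the norm of $L^2((-1,0)\times(t_0,t_1))$. For $n\ge2$ and $p=3n-3$, set
\[
e_i=p^{-i}\|\phi^{p+i}\partial_x^iY_n\|\quad(0\le i\le3),\qquad D_n=e_0,\qquad E_n=e_0+e_1+e_2+e_3 .
\]
For $j\ge0$, set $S_j=\sum_{i=0}^2\|\phi^{3j+i+1}\partial_x^iY_j\|_\infty$. The constants below may depend on $y$, but not on $n$ or $j$. A function $g$ vanishing for $x=-1$ and for $t=t_0$ satisfies $\|g\|_\infty\le C\|g_{xt}\|$. Hence
\begin{equation}\label{sob}
S_j\le Cj^4(E_j+E_{j+1}),\qquad j\ge2 .
\end{equation}
Since $\partial_xY_n(0,t)=0$, an integration by parts gives $e_i^2\le e_{i-1}(e_{i+1}+4e_i)$ for $i=1,2$. Therefore
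\begin{equation}\label{interp}
E_n\le C(e_0+e_3).
\end{equation}

\noindent{\sc Claim 1.} Let $F=-\partial_t^n((a+y)y_x)$ and $f=p^{-3}\|\phi^{p+2}F\|+p^{-4}\|\phi^{p+3}F_x\|$. Then
\[
27e_3^2\le(2+6/p)^6e_0^2+Cp^{-2}E_n^2+CE_nf .
\]

Write $Y=Y_n$, so that $Y_t+Y_{xxx}=F$. For $i=0,1,2$ we use \eqref{kato} with $V=\partial_x^iY$, $G=\partial_x^iF$ and the weight
\[
\varphi_i=3^i\zeta^{2p+6}\,\partial_x^{4-2i}\frac{(1+x)^{2p+7}}{2p+7}.
\]
We add the three identities and integrate in time. The terms at $t=t_0$ and $x=-1$ vanish, and those at $t=t_1$ are nonnegative. As $3\partial_x\varphi_i=\partial_x^3\varphi_{i+1}$ for $i=0,1$, the corresponding integrals of $Y_x^2$ and $Y_{xx}^2$ cancel.

At $x=0$ we have $Y=Y_x=F=0$, hence $Y_{xxx}=0$ and $Y_{xxxx}=F_x$. The three boundary terms are thus $0$, $-\varphi_1Y_{xx}^2$ and $3\varphi_1Y_{xx}^2+2\varphi_2Y_{xx}F_x$. The last product cancels when $2\int\varphi_2Y_{xx}F_{xx}$ is integrated by parts, and what remains is nonnegative. We obtain
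\begin{multline*}
27\|\phi^{p+3}Y_{xxx}\|^2\le(2p+6)^6\|\phi^pY\|^2+\sum_{i=0}^2\iint\partial_t\varphi_i\,(\partial_x^iY)^2\\
+2\iint\big(\varphi_0YF+\varphi_1Y_xF_x-(\varphi_2Y_{xx})_xF_x\big).
\end{multline*}
Now $|\partial_t\varphi_i|\le Cp^{4-2i}\phi^{2p+2i}$, $\varphi_i\le Cp^{3-2i}\phi^{2p+2i+2}$ and $\partial_x\varphi_2=9\phi^{2p+6}$. The Cauchy--Schwarz inequality and a division by $p^6$ prove Claim 1.

\smallskip
For $n\ge4$, put
\[
\Sigma_n=n^{-2}\sum_{1\le j\le n/2}\binom njS_jE_{n-j}.
\]
For $i=0,1$, Leibniz' rule expresses $\partial_x^iF$ through $\partial_x^{i+1}Y_n$ and the products $\binom nj\partial_x^{i_1}Y_j\,\partial_x^{i_2}Y_{n-j}$ with $j\le n/2$ and $i_1+i_2=i+1$. We write $\phi^{p+i+2}=\phi^{3j+i_1+1}\phi^{3(n-j)-3+i_2}$ and estimate the first factor in $L^\infty$. This gives $f\le C(n^{-2}E_n+\Sigma_n)$. Moreover $D_{n+1}\le p^3(e_3+f)$, because $Y_{n+1}=F-Y_{xxx}$.

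Since $\sqrt{64/27}=(2/\sqrt3)^3<\rho_1^{-3}$, Claim 1, \eqref{interp} and Young's inequality provide $\mu<1$ and $n_0\ge4$ such that
\begin{equation}\label{rec}
E_n\le C(D_n+\Sigma_n),\qquad D_{n+1}\le p^3\big(\mu\rho_1^{-3}D_n+C\Sigma_n\big),\qquad n\ge n_0 .
\end{equation}

\noindent{\sc Claim 2.} $S_j\le Cj^4(3j)!\,\rho_1^{-3j}$ for all $j\ge1$.

For $0<\rho\le\rho_1$, let $w_n=(3n)!\rho^{-3n}$ and
\[
d_n=\frac{D_n}{w_{n-1}},\quad\xi_n=\frac{E_n}{w_{n-1}},\quad\sigma_j=\frac{S_j}{w_j},\quad\Xi_n=\max_{2\le j<n}\xi_j,\quad\Lambda_n=\sum_{1\le j\le n/2}4^{-j}\sigma_j .
\]
For $j\le n/2$ we have $\binom{3n-3}{3j}\ge\binom{n-1}j^3\ge\frac18\binom nj^3$ and $\binom nj\ge2^j$. Thus $\Sigma_n\le8n^{-2}\Lambda_n\Xi_nw_{n-1}$. By \eqref{sob} and \eqref{rec}, there is $C_1\ge1$, independent of $\rho$, such that for $j\ge2$ and $n\ge n_0$
\[
\sigma_j\le C_1j^4(\xi_j+\xi_{j+1}),\qquad\xi_n\le C_1(d_n+n^{-2}\Lambda_n\Xi_n),\qquad d_{n+1}\le\mu d_n+C_1n^{-2}\Lambda_n\Xi_n .
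\]
Let $P_n(M)$ be the property ``$d_n\le M$ and $\Xi_n\le2C_1M$''. For $n\ge n_0$, $P_n(M)$ implies $P_{n+1}(M)$ provided that
\begin{equation}\label{cond}
2C_1^2\Lambda_n\le(1-\mu)n^2 .
\end{equation}

If $\sigma_1\le1$ and $P_n(1)$ holds, then $\Lambda_n$ is bounded by a constant depending only on $C_1$. So \eqref{cond} then holds if $n\ge n_1$, where $n_1\ge n_0$ is independent of $\rho$. For $\rho$ small, $\sigma_1\le1$ and $P_{n_1}(1)$ are true. By induction $P_n(1)$ holds for all $n\ge n_1$, and $\sigma_j=O(j^4)$ for this $\rho$.

Suppose now that $\sigma_j=O(j^4)$ for some $\rho$, and replace $\rho$ by $\min(2^{1/3}\rho,\rho_1)$. The new $\sigma_j$ are $O(2^jj^4)$, so $\Lambda_n$ is bounded and \eqref{cond} holds for all $n\ge n_2$, for some $n_2\ge n_0$. As $P_{n_2}(M)$ is true for some $M$, we get $\sigma_j=O(j^4)$ again. Finitely many steps lead to $\rho=\rho_1$, which proves Claim 2.

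Since $|z^{(j)}|\le S_j$ on $[t_0',t_1]$, and since $t_0'$ and $\rho_1<\sqrt3/2$ are arbitrary, the proposition follows.
\end{proof}

We also need some regularity up to the controlled end. No sharp constant is involved, and the proof is given in the appendix.

\begin{lem}\label{bdry}
Let $y_0\in L^2(-1,0)$ and $u\in C^\infty([0,T])$. The solution of \eqref{kdv}--\eqref{ic} is smooth on $[-1,0]\times(0,T]$. If $u\in G^3([0,T])$ and $0<t_0<T$, it extends to a smooth real solution of \eqref{kdv} on $[-L,0]\times[t_0,T]$ for some $L>1$.
\end{lem}

\subsection{Proof of Theorem \ref{thm1}(i)}\label{nec}
Extend $u$ to $[0,2T]$ in the same class, using Borel's theorem or its Gevrey version \cite[Proposition 3.6]{MRR}. Let $I=(T/4,2T)$. By Lemma \ref{bdry}, $y$ is a smooth solution on $[-L,0]\times\bar I$, with $L=1$ in general and $L>1$ if $u\in G^3$. Let $R<L$. By Proposition \ref{smooth}, $z=y_{xx}(0,\cdot)\in\GG_R(I)$. In view of Proposition \ref{flat}, it suffices to prove that
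\begin{equation}\label{ident}
y=y^z\quad\text{on }(-R,0]\times I .
\end{equation}

Fix $t\in I$, and let $(x_*,0]$ be the largest such subinterval of $(-R,0]$ free of poles of $y^z(\cdot,t)$. For $x'\in(x_*,0)$, the function $y^z$ is smooth on $[x',0]\times I'$ for some open interval $I'\ni t$. The difference $v=y-y^z$ solves
\[
v_t+v_{xxx}+(a+y)v_x+y^z_xv=0
\]
and vanishes to infinite order at $x=0$. Extend $v$, $y$ and $y^z_x$ by zero to $x>0$. By the unique continuation theorem of Saut and Scheurer \cite{SS}, an $L^2_tH^3_x$ solution of such an equation in a rectangle, with bounded coefficients, that vanishes in a vertical strip vanishes identically. Hence $y(\cdot,t)=y^z(\cdot,t)$ on $(x_*,0]$. As $y$ is bounded, $x_*$ is not a pole. So $x_*=-R$, and \eqref{ident} follows. \qed

\section{Reachable states}\label{sec3}

\subsection{A nonlinear Borel theorem}
We now attach a flat output to each element of $\MM_R$, with an arbitrarily small loss in $R$.

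\begin{prop}\label{borel}
Let $1<R'<R$ and $f\in\MM_R$. There is a real function $z\in\GG_{R'}(\R)$ such that $z^{(n)}(0)=(J_nf)''(0)$ for all $n$, and hence $y^z(\cdot,0)=f$. Moreover, there is a compact set $\Gamma\subset\HH_R$, free of poles of $f$, with the following property. If $f_j\in\MM_R$ and $f_j\to f$ uniformly on $\Gamma$, then the functions $z_j$ attached to $f_j$ can be chosen so that $z_j\to z$ in $\GG_{R'}(\R)$.
\end{prop}

\begin{proof}
Let $q=-f/6$. Choose $R_1\in(R',R)$ so that no pole lies on $\partial\HH_{R_1}$. Join each vertex $v$ of $\HH_{R_1}$ to $0$ by a polygonal path $\gamma_v$ that avoids the poles and whose directions make an angle at most $\pi/6$ with $-v$. Let $\Gamma$ be the union of $\partial\HH_{R_1}$ and these six paths.

If $\kappa$ is large and $k\in D_\pm$, there is exactly one vertex $v_\pm$ with $v_\pm^3=\mp R_1^3$ and $|\arg(-kv_\pm)|\le\pi/4$. It is a locally constant function of $k$. Let $\psi_\pm=e^{kx}N_\pm$ be the solution of \eqref{lax1} with $N_\pm(v_\pm)=1$ and $N_\pm'(v_\pm)=0$. By (M1), it is meromorphic in $\HH_R$, and in particular single-valued. Along any path from $v_\pm$ that avoids the poles,
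\begin{equation}\label{volt}
N_\pm(x)=1+\int_{v_\pm}^x\frac{1-e^{-2k(x-s)}}{2k}\,(qN_\pm)(s)\,ds,\qquad N_\pm'(x)=\int_{v_\pm}^xe^{-2k(x-s)}(qN_\pm)(s)\,ds .
\end{equation}
On $\gamma_{v_\pm}$ we have $\re(k\,dx)\ge\cos(5\pi/12)|k||dx|$. Gronwall's lemma gives $N_\pm=1+O(1/k)$ and $N_\pm'=O(1/k)$ on this path. Thus
\[
m_\pm(k):=\psi_\pm'(0)/\psi_\pm(0)=k+O(1/k),
\]
and $m_\pm$ is holomorphic in $D_\pm$ if $\kappa$ is large.

Let $k\in D_+\cap D_-$. By \eqref{rays}, the vertices $v_+$ and $v_-$ are adjacent, and $\re(kx)=-\frac{\sqrt3}2R_1|k|+O(1)$ on the side joining them. Using \eqref{volt} along this side, we get $N_+'(v_-)=O(1)$. Since $\psi_\pm$ are single-valued, their Wronskian can be computed either at $0$ or at $v_-$:
\[
(m_+-m_-)N_+(0)N_-(0)=e^{2kv_-}N_+'(v_-)=O\big(e^{-\sqrt3R_1|k|}\big).
\]
So $(m_+,m_-)$ is an $R_1$-pair. Its constants depend only on $a$, $\Gamma$ and a bound for $\sup_\Gamma|f|$. By \eqref{volt}, uniform convergence on $\Gamma$ implies convergence of the pairs.

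Let $\tilde\psi$, $\tilde q$, $\tilde y$ and $U$ be attached to this pair as in Lemma \ref{dress}. Part (b) of that lemma, with $(\alpha,\beta)=(h,hm)$, shows that $(0,0)\in U$ and that $\tilde\psi_x/\tilde\psi=m$ at $(0,0)$.

We claim that $\tilde y(\cdot,0)=f$. The Riccati equation $\sigma'+\sigma^2=q+k^2$ has a unique formal solution $k+\sum_{j\ge1}s_j[q]k^{-j}$, given by
\[
2s_1=q,\qquad2s_{j+1}=-s_j'-\sum_{i=1}^{j-1}s_is_{j-i}.
\]
The numbers $s_j[q](0)$ determine the derivatives of $q$ at $0$ one after the other. The expansion of $\tilde\psi_x/\tilde\psi$ given by \eqref{exp} is such a formal solution for $\tilde q$. So $m$ has an asymptotic expansion with coefficients $s_j[\tilde q(\cdot,0)](0)$.

On the other hand, let $k\to+\infty$ on the real axis, so that $m=m_+$. Along $\gamma_{v_+}$, the function $d=\psi_+'/\psi_+-k-\sum_{j\le n}s_j[q]k^{-j}$ satisfies
\[
d'+(2k+O(1))d=O(k^{-n}),\qquad d(v_+)=O(1).
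\]
Hence $d(0)=O(k^{-n})$ for every $n$, and the coefficients of $m$ are also the numbers $s_j[q](0)$. Thus $q$ and $\tilde q(\cdot,0)$ have the same Taylor series at $0$, and the claim follows.

Choose $\tau>0$ with $\{0\}\times[-\tau,\tau]\subset U$, and a cutoff $\zeta$ supported in $(-\tau,\tau)$ and equal to $1$ near $0$. Since $\tilde y$ solves \eqref{kdv}, we have $\partial_t^n\tilde y_{xx}(0,0)=(J_nf)''(0)\in\R$. By Lemma \ref{dress}(d) and (e), $z=\zeta\re\tilde y_{xx}(0,\cdot)$ has the required properties. The equality $y^z(\cdot,0)=f$ follows from (M2) and (J).
\end{proof}

\subsection{Proof of Theorem \ref{thm1}(ii)}
Let $y_1\in\MM_R$, and let $z$ be given by Proposition \ref{borel} for $f=y_1$. Then $y^z$ has no pole on $[-1,0]\times\{0\}$, hence none on $[-1,0]\times[-T,0]$ for small $T>0$. By Proposition \ref{flat}, $y(x,t)=y^z(x,t-T)$ is the desired solution. \qed

\subsection{Proof of Theorem \ref{thm2}}
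(i) Let $\bar y$ be a trajectory from $y_0$ to $\bar y_1$ with a control in $G^3$. By Section \ref{nec}, after an extension in time, $\bar y=y^{\bar z}$ on $[-1,0]\times I$, where $I=(T/4,2T)$ and $\bar z\in\GG_{R'}(I)$ for some $R'\in(1,R)$. Let $z$ and $\Gamma$ be given by Proposition \ref{borel} for $f=\bar y_1$. It is enough to show that if $f_j\in\MM_R$ and $f_j\to\bar y_1$ uniformly on $\Gamma$, then $f_j\in\RR_T(y_0)$ for large $j$.

Take $z_j\to z$ as in that proposition, and a cutoff $\zeta$ equal to $0$ for $t\le3T/4$ and to $1$ near $T$. The functions
\[
\tilde z_j(t)=\bar z(t)+\zeta(t)(z_j-z)(t-T)
\]
tend to $\bar z$ in $\GG_{R'}(I)$. Since $\bar z^{(n)}(T)=z^{(n)}(0)$, we have $\tilde z_j^{(n)}(T)=z_j^{(n)}(0)$ for all $n$. By Proposition \ref{flat}, for large $j$ the solution $y^{\tilde z_j}$ belongs to $G^{1,3}([-1,0]\times[T/2,T])$. It equals $\bar y$ for $T/2\le t\le3T/4$, and $f_j$ for $t=T$. Continued by $\bar y$ for $t\le T/2$, it is a trajectory from $y_0$ to $f_j$ with a control in $G^3$.

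(ii) Fix $R'\in(1,R)$ and a cutoff $\zeta$ equal to $0$ near $0$ and to $1$ near $T$. Let $z_0$ and $z_1$ be attached to $y_0$ and $y_1$ by Proposition \ref{borel}, and put
\begin{equation}\label{glue}
z(t)=(1-\zeta(t))z_0(t)+\zeta(t)z_1(t-T).
\end{equation}
Then $y^z(\cdot,0)=y_0$ and $y^z(\cdot,T)=y_1$. For $f=0$, the construction of Proposition \ref{borel} gives $m_\pm=k$ and the zero flat output. So, along any sequence of states $y_0,y_1$ tending to $0$ uniformly in $\HH_R$, we can arrange that $z\to0$ in $\GG_{R'}(\R)$. By Proposition \ref{flat}(b), $y^z$ eventually belongs to $G^{1,3}([-1,0]\times[0,T])$. This proves the existence of $\delta$.

(iii) We move along a path of steady states, in the spirit of \cite{CT}. For $c\ge0$, the first integral $f_c'^2=2cf_c-af_c^2-f_c^3/3$ shows that $f_c$ is bounded on $\R$. By (J), $f_c=y^z$ for $z\equiv c$. Let $\zeta$ be a cutoff equal to $0$ near $0$ and to $1$ near $1$, and let $z=c+(c'-c)\zeta$. By Proposition \ref{flat}(b), the set of $(c,c')\in[0,\infty)^2$ for which $y^z$ has no pole in $[-1,0]\times[0,1]$ is relatively open, and it contains the diagonal. For such $(c,c')$, $y^z$ joins $f_c$ to $f_{c'}$ with a $G^3$ control that is constant near both ends. By compactness, finitely many such steps lead from $0$ to any $f_c$. \qed

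\begin{rem}\label{remlin}
For the linear equation, Propositions \ref{flat} and \ref{borel} reduce to Fourier analysis. Let $y_1$ be holomorphic in $\HH_R$, real on $[-1,0]$, and compatible at $0$ for the linear equation. Let $1<R_3<R_2<R_1<R$. In Cauchy's formula on $\partial\HH_{R_1}$, write the kernel on each side as a Laplace integral. This gives $y_1(x)=\int e^{kx}F(k)\,dk$, where $k$ runs over the six rays $\{k^3\in i\R\}$ and $|F|\le Ce^{-\sqrt3R_1|k|/2}$. With a cutoff $\zeta$ equal to $1$ near $T$ and of small support, the function
\[
z(t)=\zeta(t)\re\int k^2e^{-(k^3+ak)(t-T)}F(k)\,dk
\]
is in $\GG_{R_2}(\R)$. Hence $|\hat z(\omega)|\le Ce^{-\sqrt3R_2|\omega|^{1/3}/2}$. The solution $g$ of $g'''+ag'+i\omega g=0$ with Cauchy data $(0,0,1)$ at $0$ is $O(e^{\sqrt3R_3|\omega|^{1/3}/2})$ in $\HH_{R_3}$. So $y=\frac1{2\pi}\int g(x,\omega)\hat z(\omega)e^{i\omega t}\,d\omega$ is a $G^{1,3}$ solution. Comparing Taylor series at $x=0$ gives $y(\cdot,0)=0$ and $y(\cdot,T)=y_1$. Thus \cite[Theorem 1.2]{MRRR} holds with $\HH_R$ in place of the disk, for every $R>1$ and every $a\ge0$.
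\end{rem}

\subsection{Proof of Theorem \ref{thm3}}
For (i), take $y^z$ with $z$ as in \eqref{glue}. Its construction did not use any smallness.

We turn to (ii). By Lemma \ref{bdry}, the trajectory is smooth for $t>0$. Let $\psi(\cdot,t)$ be given by \eqref{defE} for $f=y(\cdot,t)$. It solves \eqref{lax1} with $k^2=-a/4$. By \eqref{lax3}, so does $\omega=\psi_t-2q\psi_x+q_x\psi$. By \eqref{bc}, $\omega=\omega_x=0$ at $x=0$, and therefore $\omega=0$. Eliminating $q$, we find
\[
(\psi^2)_t+(\psi^2)_{xxx}=6(\psi_x^2)_x+\frac a2(\psi^2)_x .
\]
Multiply by $s^6$, where $s=1+x$, and integrate over $(-1,0)$:
\[
\frac d{dt}\EE(y(\cdot,t))=4+120\int s^3\psi^2-36\int s^5\psi_x^2-3a\int s^5\psi^2 .
\]
From $\int s^3\psi^2=-\frac12\int s^4\psi\psi_x$ we get $\int s^5\psi_x^2\ge4\int s^3\psi^2$. Hence $\frac d{dt}\EE\le4-24\EE$. Since $\EE$ is continuous on $L^2(-1,0)$, the stated bound follows.

As $\EE(f)\to\infty$ when $f$ is a constant tending to $-\infty$, the set $\bigcup_T\RR_T(y_0)$ is not dense. Finally, for any initial state in $L^2(-1,0)$ and $u=0$, the states $y(\cdot,t)$ belong to $\MM$ by Theorem \ref{thm1} and tend to that initial state as $t\to0$. So $\MM$ is dense. \qed

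\appendix
\section{Proofs of two lemmas}

\subsection{Proof of Lemma \ref{inv}}
The function $B=A^{-1}$ is smooth, and $B^{(n)}=-B\sum_{j=1}^n\binom njA^{(j)}B^{(n-j)}$ for $n\ge1$. Let $a_n$ and $b_n$ be the terms of the series defining $\|A\|_{R,I}$ and $\|B\|_{R,I}$. For $0<j<n$ we have $\binom nj\binom{3n}{3j}^{-1}\le\binom nj^{-2}\le n^{-2}$. Hence
\[
b_n\le b_0^2a_n+b_0\|A\|_{R,I}\,n^{-2}\max_{j<n}b_j .
\]
This shows first that $(b_n)$ is bounded, and then that it is summable. \qed

\subsection{Proof of Lemma \ref{bdry}}
Assume first that $y$ is smooth on $[-1,0]\times[0,T]$. Let $\tau=t/T$, $Y_n=\partial_t^ny$,
\[
b_n=\|\tau^{2n}Y_n\|_X,\qquad\Pi_n=\sum_{0<j<n}\binom njb_jb_{n-j}.
\]
Until \eqref{rough}, the constants depend only on $a$, $T$ and a bound for $b_0$, and $\|\cdot\|$ is the norm of $L^2(-1,0)$. For $n\ge1$, the function $V=Y_n-x^2u^{(n)}$ satisfies $V(-1,t)=V(0,t)=V_x(0,t)=0$ and $V_t+V_{xxx}+((a+y)V)_x=G$, where
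\[
G=-x^2u^{(n+1)}-u^{(n)}((a+y)x^2)_x-\frac12\sum_{0<j<n}\binom nj(Y_jY_{n-j})_x .
\]
In \eqref{kato} with the weight $(2+x)\tau^{4n}$, the boundary term is nonnegative. So
\[
\frac d{dt}\int(2+x)\tau^{4n}V^2+3\tau^{4n}\|V_x\|^2\le C\tau^{4n}\|V\|\Big(\frac n\tau\|V\|+(1+\|y\|_{H^1})\|V_x\|+\|G\|\Big).
\]
We use $\|V\|\le C\|V_x\|^{2/3}\|V\|_{H^{-2}}^{1/3}$, Young's inequality and Gronwall's lemma to get
\[
\|\tau^{2n}V\|_X\le Cn^{3/2}\|\tau^{2n-2}V\|_{L^2(0,T;H^{-2})}+C\|\tau^{2n}G\|_{L^1(0,T;L^2)} .
\]
In the first term we substitute $Y_n=-\partial_t^{n-1}(y_{xxx}+ay_x+yy_x)$ and use $\|(fg)_x\|_{H^{-2}}\le C\|f\|\|g\|$. In the second one we use $\|(fg)_x\|\le C\|f\|_{H^1}\|g\|_{H^1}$. For some $C_2\ge1$ and all $n\ge1$, this yields
\begin{equation}\label{rough}
b_n\le C_2n^{3/2}\big(\|u^{(n)}\|_\infty+\|u^{(n+1)}\|_\infty+b_{n-1}+\Pi_{n-1}\big)+C_2\Pi_n .
\end{equation}

Thus each $b_n$ is bounded in terms of $b_0$ and $u$. If $u\in G^3$, then $b_n\le\delta A^nn!^3$ for $n\ge1$, with $\delta=1/(2C_2)$ and $A$ large. Indeed, since $\sum_{0<j<n}\binom nj^{-2}\le1$, the induction hypothesis gives $C_2\Pi_n\le\frac\delta2A^nn!^3$. The other terms in \eqref{rough} are at most $CA^{n-1}n!^3$, with $C$ independent of $n$ and of large $A$.

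A general $y_0$ is the $L^2$ limit of smooth data that are compatible with $u$ to all orders. To see this, choose by Borel's theorem a smooth $g$ with $(J_ng)(-1)=u^{(n)}(0)$ for all $n$, cut it off near $-1$, and add functions in $C_c^\infty(-1,0)$. The solutions converge in $X$, so the bounds on $b_n$ pass to the limit. Hence $y\in C^\infty((0,T];H^1)$, and \eqref{kdv} gives smoothness in $x$. If $u\in G^3$, then $y$ is Gevrey of order $3$ on $[t_0,T]$ with values in the algebra $H^1$. By \eqref{kdv}, the same is true with values in $H^3$. So $y$, $y_x$ and $y_{xx}$ at $x=-1$ belong to $G^3([t_0,T])$.

It remains to solve \eqref{kdv} for small $\xi=x+1$ with these Cauchy data. With $\mathcal I=\int_0^\xi$, the problem reads
\[
W=P-\mathcal I^3W_t-\mathcal I^2\big(aW+\tfrac12W^2\big),
\]
where $P$ is a polynomial of degree $2$ in $\xi$ with coefficients in $G^3([t_0,T])$. On real formal series $W=\sum_iW_i(t)\xi^i/i!$, the norm
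\[
\sum_{i,n\ge0}\frac{\varepsilon^i\rho^{3n}}{(i+3n)!}\sup_{[t_0,T]}|W_i^{(n)}|
\]
is submultiplicative. The operators $\mathcal I$ and $\mathcal I^3\partial_t$ have norms at most $\varepsilon$ and $(\varepsilon/\rho)^3$. Choose $\rho$ so that the norm of $P$ is bounded for $\varepsilon\le1$. For small $\varepsilon$, the contraction principle gives a solution $W$. Its series converges with all its derivatives for $|\xi|<\varepsilon$. By \eqref{kdv}, all the derivatives of $W$ and $y$ agree at $x=-1$, so $W$ extends $y$ smoothly. \qed

\end{document}
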